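\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\tP}{\widetilde{\mathcal P}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Br}{\mathsf{Br}}
\newcommand{\Ger}{\mathsf{Ger}}
\DeclareMathOperator{\BAR}{Bar}
\DeclareMathOperator{\Cob}{Cob}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
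\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Monoidal categories quantizing Courant algebroids\\ with a Dirac structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a monoidal category which quantizes an arbitrary Dirac structure $A$ in an arbitrary Courant algebroid $E$. It comes from a deformation of the operad of $A$-polydifferential operators whose classical limit is the pair $(E,A)$. No Dirac complement of $A$ is needed. We then show that every Hamiltonian space of $(E,A)$, in particular every quasi-Poisson manifold and every Poisson homogeneous space, is quantized by a module category. The last part finds other Dirac structures of $E$ inside this one quantization. Those transverse to $A$ are exactly the first order terms of associative multiplications in the operad. If $A$ is integrable, those meeting $A$ with constant rank are recovered from module categories.
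\end{abstract}

\section*{Introduction}

Courant algebroids grew out of the work of Courant \cite{Cou} and of Liu, Weinstein and Xu \cite{LWX}. Much of their geometry is carried by their Dirac structures, the Lagrangian subbundles which are closed under the bracket. A Courant algebroid $E$ with a Dirac structure $A$ is called a \emph{Manin pair}. Poisson and twisted Poisson manifolds, Lie bialgebras and the targets of group valued moment maps all give Manin pairs.

Laurent-Gengoux and Wagemann \cite{LW} look for a single object attached to a Courant algebroid from which the objects attached to its various Dirac structures can be extracted. They pose this for integration. For the standard Courant algebroid they propose a Lie rackoid, in which they find the groupoids of integrable Poisson structures. We take up the same question for quantization, and for all Courant algebroids which contain a Dirac structure.

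Over a point, Manin pairs are the classical limits of quasi-Hopf algebras \cite{Dr1}. They were quantized by Etingof-Kazhdan \cite{EK1} when $A$ has a Dirac complement, and by Enriquez-Halbout \cite{EH} in general, see also \cite{SS}. Over a manifold, Kontsevich \cite{Kon} treated Poisson structures, Calaque \cite{Cal} triangular Lie bialgebroids, and \v Severa \cite{Sev} twisted Poisson structures. Xu \cite{Xu} conjectured that Lie bialgebroids are quantizable. Morand \cite{Mor} conjectured that general Manin pairs have a universal quantization. The general case is of a different nature. A Dirac complement need not exist \cite{ARZ}, and then there is no base algebra over which a quantum groupoid could live.

A second Dirac structure corresponds to a Poisson homogeneous space \cite{Dr2,LWX2}. Quantizing these is a problem already over a point, where special classes were treated in \cite{EK2}. The related problem for quasi-Poisson manifolds was raised in \cite{EE}. Even for a Lie algebra acting by Poisson vector fields, the existence theorem of \cite{Dol} assumes an invariant connection.

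The closest general results belong to derived geometry, where a Manin pair is a $1$-shifted Poisson structure \cite{Saf}. Shifted Poisson and coisotropic structures are quantized in \cite{CPTVV,MS,Pri} by homotopy algebras and dg categories. Here we obtain ordinary algebras, which deform enveloping algebras and have an explicit classical limit.

Our basic object is the non-symmetric operad
$$\cO_0(n)=U\otimes_R\dots\otimes_RU\qquad(n\text{ factors}),$$
where $R$ is the algebra of functions and $U$ the enveloping algebra of $A$. It contains an associative element $m=1\otimes1$. We deform the operad without asking that $m$ remain associative. For a lift $J$ of $m$, the first order term of $[J,-]$ and the second order term of $[J,J]$ give back the Courant algebroid. Over a point this is Drinfeld's notion of quantization, and for associative $J$ it is Xu's.

The first main theorem, Theorem \ref{main1}, says that \emph{every Manin pair has such a quantization}. It yields a deformation $U_\hbar$ of $U$ whose modules form a monoidal category. The second main theorem, Theorem \ref{main2}, says that \emph{every Hamiltonian space of the pair is quantized by a module category over it}. Neither has any further hypothesis. In Section \ref{dirac} we extract other Dirac structures from this quantization (Theorem \ref{complements} and Proposition \ref{homogeneous}). We also show that a Hamiltonian space has an equivariant deformation of its algebra of functions as soon as one second cohomology group vanishes (Proposition \ref{algebra}).

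The proof starts from Tamarkin's idea \cite{Ta2} of quantizing by the bar construction of a brace algebra, and uses the theorems of \cite{DTT} and \cite{DW}. We make the cobracket inner by adjoining a generator. We twist by this generator although it is not a Maurer-Cartan element, and obtain a curved operad. The curvature is then removed by an element of arity one. This step destroys the multiplication, but not the operad.

We work with global sections and make choices. We claim neither uniqueness nor the universal graph formulas which Morand's conjecture also asks for.

\medskip
\noindent{\bf Conventions.} Put $K=\R[[\hbar]]$. Complete $K$-modules are separated, and \emph{topologically free} means of the form $V[[\hbar]]$. Tensor products and direct sums over $K$ are completed in each degree. The index $0$ denotes reduction modulo $\hbar$, and Koszul signs are understood. We use two standard facts.
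\begin{itemize}
\item[(K1)] A map from a complete module to a topologically free one is bijective if it is so modulo $\hbar$.
\item[(K2)] Suppose that a complex of topologically free modules has, modulo $\hbar$, cohomology only in degree $0$. Then the same holds for the complex itself, its $H^0$ is topologically free, and cocycles of degree $0$ modulo $\hbar^n$ lift to cocycles.
\end{itemize}

\section{The operad of a Dirac structure}

This section defines what we mean by a quantization and relates it to monoidal categories.

\subsection{Manin pairs and Hamiltonian spaces}

Let $(E,A)$ be a Manin pair over $M$, with anchor $\rho$. Put $R=C^\infty(M)$, $L=\Gamma(A)$ and $B=\Gamma(\Lambda A)$. We regard $B$ as a Gerstenhaber algebra in which $[X,f]=\rho(X)f$ and each $[x,-]$ is a left derivation.

Choose a Lagrangian complement of $A$ and identify it with $A^*$. By \cite{Roy,ILX}, the Courant structure is then equivalent to a derivation $\delta$ of degree $1$ of the Gerstenhaber algebra $B$ and an element $\varphi\in\Gamma(\Lambda^3A)$ with
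\begin{equation}\label{quasi}
\delta^2=[\varphi,-],\qquad\delta\varphi=0.
\end{equation}
Up to sign, $\delta$ is the differential given by the anchor and the projected bracket of $A^*$, and $\varphi(\xi,\eta,\zeta)=\langle[\xi,\eta],\zeta\rangle$. The other complements are indexed by $r\in\Gamma(\Lambda^2A)$ and have the data
\begin{equation}\label{twist}
\delta+[r,-],\qquad\varphi+\delta r+\tfrac12[r,r].
\end{equation}
A complement is a Dirac structure if and only if its trivector vanishes.

For a manifold $P$, put $R_P=C^\infty(P)$ and let $\cX_P$ be the Gerstenhaber algebra of multivector fields. An action of $A$ along a map $\nu:P\to M$ gives a morphism $\rho_P:B\to\cX_P$.

\begin{defi}[\cite{ILX,BIS}]
A \emph{Hamiltonian space} is such an action together with a bivector field $\pi_P$ satisfying
$$\rho_P(\delta x)=[\pi_P,\rho_Px]\quad(x\in B),\qquad\rho_P(\varphi)=\tfrac12[\pi_P,\pi_P].$$
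We write $\{f,g\}_P=[[\pi_P,f],g]$. A change of complement adds $\rho_P(r)$ to $\pi_P$.
\end{defi}

Over a point these are the quasi-Poisson manifolds, and for $\varphi=0$ the Poisson actions of a Lie bialgebra.

\begin{lem}
The base $M$ is a Hamiltonian space.
\end{lem}

\begin{proof}
Applying $\delta$ to $[f,g]=0$ shows that $\rho(\delta f)g$ is skew-symmetric. So there is a bivector field with $[\pi_M,f]=\rho(\delta f)$. The map $\rho\delta-[\pi_M,\rho(-)]$ is a derivation along $\rho$ of both operations and vanishes on $R$. Evaluating it on $[X,f]$ shows that it vanishes on $L$, hence on $B$. Finally, $[\frac12[\pi_M,\pi_M],f]=\rho(\delta^2f)=[\rho\varphi,f]$ for all $f$.
\end{proof}

\subsection{Definition of the operad and of its quantizations}

Let $U$ be the enveloping algebra of $A$, and $U_P=R_P\otimes_RU$ that of the action algebroid $\nu^*A$. Left $U$-modules form a monoidal category under $\otimes_R$, and left $U_P$-modules form a right module category over it. Put
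$$\cO_0(n)=U^{\otimes_Rn},\qquad\cP_0(n)=U_P\otimes_RU^{\otimes_Rn}\qquad(n\ge0).$$
Using the module structure of these tensor products, set
\begin{equation}\label{composition}
(u_1\otimes\dots\otimes u_n)\circ_i\eta=u_1\otimes\dots\otimes(u_i\cdot\eta)\otimes\dots\otimes u_n.
\end{equation}
This makes $\cO_0$ a non-symmetric operad, cf.\ \cite{Xu,Cal}. The same formula makes $(\cO_0,\cP_0)$ an operad with two colours. The slots of $\cP_0(n)$ are numbered $0,\dots,n$. Slot $0$ receives elements of $\cP_0$, and the others receive elements of $\cO_0$. We write $m\in\cO_0(2)$ and $m_P\in\cP_0(1)$ for the elements $1\otimes1$.

For any non-symmetric operad $\cO$, the space $\fg(\cO)=\prod_n\cO(n)[1-n]$ is a graded Lie algebra. Its bracket is the commutator of $\sum_i(-1)^{(i-1)(k-1)}\xi\circ_i\eta$, where $\eta$ has arity $k$. Thus $\frac12[J,J]=J\circ_1J-J\circ_2J$ in arity two. By the Hochschild-Kostant-Rosenberg theorem for Lie algebroids \cite{Cal}, the rule
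$$\chi(X_1\wedge\dots\wedge X_n)=(-1)^{n(n-1)/2}\,\text{(class of }X_1\otimes\dots\otimes X_n)$$
is an isomorphism of graded Lie algebras from $B[1]$ to the cohomology of $(\fg(\cO_0),[m,-])$. We identify the two by $\chi$.

A \emph{deformation} of $\cO_0$ is an operad $\cO$ of topologically free $K$-modules with reduction $\cO_0$. Call a lift $J\in\cO(2)$ of $m$ \emph{admissible} if $[J,J]\equiv0$ modulo $\hbar^2$. Then $[J,-]$ is a differential modulo $\hbar^2$, and we denote its Bockstein operator on $B$ by $\delta_J$. By the Jacobi identity, $\frac12\hbar^{-2}[J,J]$ reduces to a cocycle. We denote its class by $\varphi_J\in\Gamma(\Lambda^3A)$.

\begin{defi}
A \emph{quantization} of $(E,A)$ is a deformation $\cO$ containing an admissible $J$ with $\delta_J=\delta$ and $\varphi_J=\varphi$.
\end{defi}

The next lemma shows that a quantization determines the Manin pair.

\begin{lem}\label{change}
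The other admissible lifts are the $J'=J+\hbar\eta$ for which $\eta$ reduces to a cocycle. If $r$ is its class, then $(\delta_{J'},\varphi_{J'})$ is given by Formula (\ref{twist}).
\end{lem}

\begin{proof}
We have $[J',-]=[J,-]+\hbar[\eta,-]$ and
$\frac12[J',J']=\frac12[J,J]+\hbar[J,\eta]+\frac12\hbar^2[\eta,\eta]$.
\end{proof}

Now let $(\cO,\cP)$ be a deformation of $(\cO_0,\cP_0)$, and fix $J$. Call a lift $J_P\in\cP(1)$ of $m_P$ \emph{admissible} if $J_P\circ_0J_P\equiv J_P\circ_1J$ modulo $\hbar^2$. Call an element $a$ of the algebra $\cP(0)$ \emph{coinvariant} if $a\circ_0J_P\equiv J_P\circ_0a$ modulo $\hbar^2$.

\begin{defi}
We say that $\cP$ \emph{quantizes} the Hamiltonian space $P$ if, for some admissible $J_P$, every $f\in R_P$ has a coinvariant lift $\tilde f$, and
$$\tilde f\tilde g-\tilde g\tilde f\equiv\hbar\{f,g\}_P\pmod{\hbar^2}.$$
\end{defi}

The choices do not affect this bracket. Indeed, $U_P$ is a cofree $U$-comodule, so the cobar complex $\cP_0(\bullet)$ has cohomology $R_P$ in degree $0$ and no other. Modulo $\hbar^2$, two admissible $J_P$ are therefore conjugate, and two coinvariant lifts of $f$ differ by an element of $\hbar R_P$.

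\subsection{The monoidal category}

\begin{prop}\label{monoidal}
Let $(\cO,\cP)$ be a deformation, and put $U_\hbar=\cO(1)$, $S_\hbar=\cP(0)$. The complete left $U_\hbar$-modules form a monoidal category with unit $\cO(0)$, and the complete left $S_\hbar$-modules form a right module category over it, for
$$V\boxtimes W=\cO(2)\otimes_{U_\hbar\otimes U_\hbar}(V\otimes W),\qquad
N\boxtimes V=\cP(1)\otimes_{S_\hbar\otimes U_\hbar}(N\otimes V).$$
On modules killed by $\hbar$, both products are $\otimes_R$.
\end{prop}

\begin{proof}
The maps $\circ_i:\cO(n)\otimes_{U_\hbar}\cO(k)\to\cO(n+k-1)$ are bijective modulo $\hbar$ by Formula (\ref{composition}), hence bijective by (K1). So every bracketing of $V_1,\dots,V_n$, with or without units, is identified with $\cO(n)\otimes_{U_\hbar^{\otimes n}}(V_1\otimes\dots\otimes V_n)$. Coherence follows from the associativity of composition. The argument for $\cP$ is the same.
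\end{proof}

\begin{rem}
Monoidal structures given by bimodules appear in \cite{TWZ}. If $M$ is a point, $\cO(2)$ is the free right $U_\hbar\otimes U_\hbar$-module on $J$. Writing $h\circ J=J\circ\Delta(h)$ and comparing $J\circ_1J$ with $J\circ_2J$ then gives the coproduct and the associator of a quasi-bialgebra. Our classical limit becomes that of \cite{Dr1}.
\end{rem}

\section{The curved brace algebra of a Manin pair}

We now recall the results on operads which we use, and apply them to $(B,\delta,\varphi)$.

\subsection{Braces and formality}

Let $\Br$ be the braces operad of \cite{KS}, as in \cite{DW}. A $\Br$-algebra $\fD$ has $A_\infty$-products $m_n$ and braces $b\{c_1,\dots,c_n\}$. Its bar construction $\BAR\fD=\bigoplus_{n\ge0}\fD[1]^{\otimes n}$ is a dg bialgebra \cite{GJ}. The coproduct deconcatenates the words $[b_1|\dots|b_n]$. The product of two words is the sum of all their interleavings, where a letter $b$ of the first word may also absorb consecutive letters of the second into $b\{c_i,\dots,c_j\}$. The words of one letter are the primitive elements, and form the dg Lie algebra $\fD[1]$.

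The Hochschild complex $C(R_P)$ is a $\Br$-algebra. We fix signs so that its bar differential is the commutator with the one-letter word given by the product of $R_P$. For cocycles $b,c$ in any $\fD$ we write $d[b|c]=(-1)^{|b|}[b\cdot c]$. This product and the commutator make $H(\fD)$ a Gerstenhaber algebra.

A $\Ger_\infty$-structure on $V$ is a codifferential $Q$ on the coalgebra
$$\cG(V)=\Sym^{>0}\big(\mathrm{coLie}(V[1])[1]\big),$$
and morphisms are maps of these coalgebras. We write $\odot$ for the symmetric product, $\langle\dots\rangle$ for Lie words, and $\cG_+(V)=\R\oplus\cG(V)$.

Both structures can be \emph{twisted} by an element $\alpha\in\hbar V[[\hbar]]$ of degree $2$. We do not require the Maurer-Cartan equation. For a $\Br$-algebra, one replaces the bar differential by $d+[[\alpha],-]$. This keeps the braces and adds $\alpha\{\dots\}$ to each $m_n$, $n\geq2$. For a $\Ger_\infty$-algebra, multiplication by $e^\alpha$ is a coalgebra automorphism of $\cG_+(V)[[\hbar]]$, and one replaces $Q$ by $Q^\alpha=e^{-\alpha}Qe^\alpha$.

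Let $\Xi\subset\cG(\cX_P)$ be spanned by the products of Lie words in functions and vector fields, with at most one vector field in each word. It is also contained in $\cG(C(R_P))$.

\begin{theo}[Tamarkin, Dolgushev-Willwacher, Dolgushev-Tamarkin-Tsygan]\label{formality}
There is a quasi-isomorphism of operads $F:\Ger_\infty\to\Br$, inducing the identity in cohomology, with the following properties.
\begin{enumerate}
\item[(a)] For a $\Br$-algebra, the operations of $Q^\alpha$ of arity at least $2$ are obtained through $F$ from the twisted $\Br$-operations.
\item[(b)] For every manifold $P$ there is a $\Ger_\infty$-morphism $\cX_P\to C(R_P)$ whose restriction to $\Xi$ is the inclusion.
\end{enumerate}
The $L_\infty$-algebra underlying a $\Br$-algebra $\fD$ through $F$ is the dg Lie algebra $\fD[1]$.
\end{theo}

\begin{proof}
A quasi-isomorphism $F$ exists by \cite{KS,Ta1}. By \cite[Theorem 1.1]{DW} it can be chosen to be a morphism of coalgebras over the twisting comonad. This is an identity between maps of graded operads, in which the Maurer-Cartan equation plays no role, and it gives (a).

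The last assertion is \cite[Theorem 2]{DTT}. By \cite[Theorem 3]{DTT}, the inclusion $\Xi\subset\cG(C(R_P))$ commutes with the codifferentials. Both proofs apply to any $F$. The inclusion $\Xi\subset\cG(\cX_P)$ is a weak equivalence by \cite[Theorem 4 and Section 4]{DTT}. This half of that theorem holds for $R_P$ with algebraic tensor products. Indeed, filter by the number of letters minus the number of Lie words. This reduces the cobar construction of $\Xi$ to the exterior algebra of a cofibrant resolution of the module of vector fields, over a cofibrant resolution of $R_P$. That module is projective, so one obtains $\cX_P$. Injections of coalgebras are cofibrations and cofree coalgebras are fibrant \cite{Val}. Hence the first inclusion extends along the second, which gives (b).
\end{proof}

\subsection{Making the cobracket inner}

For a Gerstenhaber algebra $V$, let $\Cob V$ be the cobar construction of $\cG(V)$ along $F$ \cite[Chapter 11]{LV}. It is the free graded $\Br$-algebra on $\cG(V)$, suitably shifted. The inclusion of the generators defines a $\Ger_\infty$-morphism $\Upsilon:V\to\Cob V$. Every $\Ger_\infty$-morphism from $V$ to a $\Br$-algebra factors through $\Upsilon$ by a unique strict morphism.

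The linear part $\iota:V\to\Cob V$ of $\Upsilon$ is a quasi-isomorphism. To see this, filter by the number of arguments from $V$. The associated graded complex comes from the twisted composite of $\Br$ with the Koszul dual cooperad of $\Ger$. This composite is acyclic in arity at least $2$, since $F$ is a quasi-isomorphism.

Adjoin to $B$ a generator $u$ of degree $2$, and set
$$[u,x]=\delta x,\qquad[u,u]=2\varphi.$$
By Equation (\ref{quasi}), $B[u]$ is a Gerstenhaber algebra. A Hamiltonian space extends $\rho_P$ to a morphism $B[u]\to\cX_P$ with $u\mapsto\pi_P$. Put
$$\fB_0=\Cob B\ \subset\ \fB'=\Cob B[u],\qquad T'=\BAR\fB'.$$
Theorem \ref{formality}(b) gives, for each Hamiltonian space, a strict morphism $\psi_P:\fB'\to C(R_P)$. For $g\in R$ and $X,Y\in L$ it satisfies
\begin{equation}\label{psi}
\psi_P(\iota g)=\nu^*g,\qquad\psi_P(\iota X)=\rho_PX,\qquad\psi_P(X\odot Y)=\psi_P\langle g,X\rangle=0.
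\end{equation}
Define $\alpha\equiv\hbar\,\iota u\pmod{\hbar^2}$ by $\Upsilon(e^{\hbar u})=e^\alpha$. In $T'[[\hbar]]$ put
$$\vartheta=[\alpha],\qquad d_\vartheta=d+[\vartheta,-],\qquad\Phi=d\vartheta+\vartheta^2.$$

\begin{prop}\label{curved}
There are a topologically free graded submodule $\fB\subset\fB'[[\hbar]]$ with reduction $\fB_0$, and a map $\jmath:B[[\hbar]]\to\fB$ lifting $\iota$, with the following properties.
\begin{enumerate}
\item[(a)] The words in $\fB$ form a sub-bialgebra $T\subset T'[[\hbar]]$ which is stable under $d_\vartheta$.
\item[(b)] $\Phi=\hbar^2[\jmath\varphi]$. In particular $\Phi\in T$.
\item[(c)] $d_\vartheta[\jmath x]\equiv\hbar[\jmath\delta x]\pmod{\hbar^2}$ for $x\in B$.
\item[(d)] If $\varphi+\delta r+\frac12[r,r]=0$, there is a primitive $\gamma_r\in T$ with $\gamma_r\equiv\hbar[\iota r]\pmod{\hbar^2}$ and $\Phi+d_\vartheta\gamma_r+\gamma_r^2=0$.
\end{enumerate}
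\end{prop}

\begin{proof}
The coalgebra map $\Upsilon^u=e^{-\alpha}\Upsilon e^{\hbar u}$ fixes $1$ and satisfies
\begin{equation}\label{morphism}
Q^\alpha\Upsilon^u=\Upsilon^uQ^{\hbar u}.
\end{equation}
The components of $Q^{\hbar u}$ are the constant $\frac12\hbar^2[u,u]=\hbar^2\varphi$, the map $\hbar[u,-]$, and the product and bracket of $B[u]$. Hence $Q^{\hbar u}$ preserves $\cG_+(B)[[\hbar]]$.

Let $\jmath:\cG(B)[[\hbar]]\to\fB'[[\hbar]]$ be the corestriction of $\Upsilon^u$. Modulo $\hbar$ it is the inclusion of generators. Extend it to a morphism of graded $\Br$-algebras from the free algebra $\fB_0[[\hbar]]$ to $\fB'[[\hbar]]$, the latter equipped with the \emph{twisted} operations. This morphism is injective modulo $\hbar$. We define $\fB$ to be its image.

Evaluating Equation (\ref{morphism}) on $1$ gives (b). Evaluating it on $x\in B$ gives (c), the only further term being $\hbar^2\jmath(\varphi\odot x)$. On any $c\in\cG(B)$, it expresses the twisted differential of $\jmath c$ through $\jmath(Q^{\hbar u}c)$ and twisted $\Ger_\infty$-operations applied to elements $\jmath c'$. By Theorem \ref{formality}(a), all these terms lie in $\fB$.

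Next, $d_\vartheta$ is a biderivation with square $[\Phi,-]$. So the twisted differential of a brace or of a twisted product is a combination of braces and twisted products of the arguments, of their twisted differentials and of $\jmath\varphi$. By induction the twisted differential preserves $\fB$. This proves (a).

In (d), $\hbar(u+r)$ is a Maurer-Cartan element of $B[u]$. Its image under $\Upsilon$ is $\alpha+\jmath(e^{\hbar r}-1)$, so we take $\gamma_r=[\jmath(e^{\hbar r}-1)]$.
\end{proof}

\section{The operad of bar words}

In this section we build from $T$ a curved operad whose reduction resolves $(\cO_0,\cP_0)$, up to a trivial factor.

\subsection{Definition of the curved operad}

Let $W_P$ be the bar construction of the algebra $R_P$, with empty word $1$. The projection onto $0$-cochains induces a map of dg coalgebras $\BAR C(R_P)\to W_P$. Its kernel is spanned by the words containing a cochain of positive arity. This is a left ideal, because a brace which absorbs such a cochain has positive arity. Through $\psi_P$, the coalgebra $W_P$ thus becomes a dg module coalgebra over $T'$. We have $[b_1|\dots|b_n]\cdot1=[\psi_Pb_1|\dots|\psi_Pb_n]$ if all $b_i$ have degree $0$, and this element is zero otherwise.

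Let $\Omega_P$ be the tensor algebra on elements $\tau(c)$ of degree $|c|+1$, depending linearly on $c\in W_P$, with
$$d\tau(c)=-\tau(dc)-\sum(-1)^{|c_1|}\tau(c_1)\tau(c_2).$$
The sum runs over all deconcatenations, including those with an empty word. The rule $x\cdot\tau(c)=(-1)^{|x|}\tau(x\cdot c)$ makes $\Omega_P$ a dg module algebra over $T'$. The element $\omega=\tau(1)$ satisfies $d\omega+\omega^2=0$. We put $d_\omega=d+[\omega,-]$ and $\Omega=\Omega_M$.

\begin{lem}\label{cobar}
The cohomology of $(\Omega_P,d_\omega)$ is the unitalization $R_P^+=\R\times R_P$, in degree $0$. The function $f$ is represented by $\tau[f]$.
\end{lem}

\begin{proof}
On $\tau(c)$ with $c$ a non-empty word, $d_\omega$ is the reduced cobar differential. Moreover $d_\omega\omega=\omega^2$. So $\Omega_P$ is the free product of the bar-cobar resolution of $R_P^+$ with the algebra $\R\langle\omega\rangle$, whose augmentation ideal is acyclic.
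\end{proof}

Let $\cS'=\Omega_P\otimes T'\otimes\Omega$ be the dg algebra generated by $T'$ and by commuting copies $s(\Omega_P)$ and $t(\Omega^{\rm op})$, subject to
$$x\,s(a)=\sum\pm s(x_1\cdot a)\,x_2,\qquad x\,t(a)=\sum\pm t(x_2\cdot a)\,x_1\qquad(x\in T').$$
For $P=M$ we denote it by $\cH'$. This is the bialgebroid of Connes and Moscovici \cite{CM,Kad}.

An $\cS'$-module is an $\Omega_P$-$\Omega$-bimodule in the monoidal category of $T'$-modules. So $\cH'$-modules form a monoidal category under $\otimes_\Omega$, and $\cS'$-modules form a right module category. Formula (\ref{composition}) therefore defines a dg operad with two colours,
$$\cO'(n)=\cH'^{\,\otimes_\Omega n},\qquad\cP'(n)=\cS'\otimes_\Omega\cH'^{\,\otimes_\Omega n}.$$
It contains strictly associative elements $m$ and $m_P$, both given by $1\otimes1$.

An element $h$ of arity one, given in each colour, defines the derivation
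$$\ad h\,(\xi)=h\circ\xi-(-1)^{|h||\xi|}\sum_i\xi\circ_ih.$$
If $h\in T'$ is primitive, then $\ad h$ kills $m$ and $m_P$. The element $\mu=s(\omega)-t(\omega)$ satisfies $d\mu+\mu^2=0$. The derivation $\ad\mu$ also kills $m$ and $m_P$, because $t(\omega)\otimes1=1\otimes s(\omega)$. Thus $D=d+\ad\mu$ is a differential with $Dm=0$ and $Dm_P=0$.

On $\Omega$, $s(\Omega_P)$ and $t(\Omega)$, the differential $D$ acts as $d_\omega$. On tensor products it acts by the Leibniz rule. For $x\in T'$, the commutation relations give
\begin{equation}\label{D}
Dx=dx-\sum_{x_1\ne1}s(\tau(x_1\cdot1))\,x_2+\sum_{x_2\ne1}(-1)^{|x_1||x_2|}\,t(\tau(x_2\cdot1))\,x_1.
\end{equation}
In particular $D\vartheta=d\vartheta$, since $\alpha$ has degree $2$.

Replacing each factor $T'$ by $T$ gives subalgebras $\cH\subset\cH'[[\hbar]]$ and $\cS\subset\cS'[[\hbar]]$, and a graded suboperad $(\tO,\tP)$ with topologically free components. By Proposition \ref{curved}, it is stable under $D_\vartheta=D+\ad\vartheta$, and
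$$D_\vartheta^2=\ad\Phi,\qquad D_\vartheta\Phi=0,\qquad\Phi\in\hbar^2T.$$
The element $\vartheta$ itself does not belong to $\cH$.

\subsection{The cohomology modulo $\hbar$}

\begin{prop}\label{reduction}
The cohomology of $(\tO_0,\tP_0,D)$ is concentrated in degree $0$. As an operad, it is the product of $(\cO_0,\cP_0)$ with an operad whose components are all $\R$.
\end{prop}

\begin{proof}
For $P=M$ we have $\tP(n)=\tO(n+1)$, and $\tO_0(0)$ is covered by Lemma \ref{cobar}. So we compute with $\tP_0(n)$.

Filter by the total number of letters in the factors $T_0=\BAR\fB_0$. This filtration is increasing, exhaustive and bounded below. Let first $n=0$. By Lemma \ref{cobar}, the quasi-isomorphism $\iota$ and Formula (\ref{D}), the first page is the bar complex computing
$$\Tor^{\R\times B}(R_P^+,R^+)=\R\times\Tor^B(R_P,R).$$
As $B$ is the exterior algebra of the projective module $L$, the Koszul resolution gives $\Tor^B(R_P,R)=R_P\otimes_R\Sym_RL$. This is spanned by shuffle products of letters in $L$, which have total degree $0$.

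For $P=M$, this bar complex consists of free left $R^+$-modules and has projective homology. By the K\"unneth formula, the second page for general $n$ is
$$\R\times\big(R_P\otimes_R(\Sym_RL)^{\otimes_R(n+1)}\big).$$
It lies in total degree $0$, so the spectral sequence degenerates.

We now identify the algebra $H(\cS_0)$. Denote by $f$ the class of $s(\tau[f])$ for $f\in R_P$, and by $X$ the class of $[\iota X]$ for $X\in L$. For $g\in R$, Formulas (\ref{psi}) and (\ref{D}) give
\begin{align*}
D[\iota g]&=t(\tau[g])-s(\tau[\nu^*g]),\\
D[\iota g|\iota X]&=[\iota g\cdot\iota X]-s(\tau[\nu^*g])[\iota X],\\
D[\iota X|\iota g]&=-[\iota X\cdot\iota g]+t(\tau[g])[\iota X].
\end{align*}
The commutator of $[\iota X]$ with $s(\tau[f])$ is $s(\tau[\rho_P(X)f])$. Its commutator with $[\iota Y]$ is the word whose letter is $[\iota X,\iota Y]$. Up to sign, the generators $w=X\odot Y$ and $w=\langle g,X\rangle$ of $\fB_0$ have the differentials
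$$[\iota X,\iota Y]-\iota[X,Y]\qquad\text{and}\qquad\tfrac12(\iota g\cdot\iota X+\iota X\cdot\iota g)-\iota(gX).$$
By Formula (\ref{psi}), both are killed by $\psi_P$ and $\psi_M$, so $D[w]=d[w]$.

Thus the classes $f$ and $X$ satisfy the defining relations of $U_P$, with the class of $s(\tau[1])$ as unit. We obtain an algebra map $\R\times U_P\to H(\cS_0)$. Taking tensor products gives maps $\R\times\cP_0(n)\to H(\tP_0(n))$.

These maps respect the Poincar\'e-Birkhoff-Witt filtration. The longest part of a product of words is their shuffle product, so they are bijective on associated graded spaces, hence bijective. They respect compositions, because $s(\tau[f])$ acts on the first factor of a tensor product and the primitive element $[\iota X]$ acts by the Leibniz rule.
\end{proof}

\section{Quantization of Manin pairs and of Hamiltonian spaces}

We remove the curvature, pass to cohomology, and compute the classical limit.

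\subsection{Removing the curvature}

\begin{lem}\label{uncurve}
The equation $\Phi+D_\vartheta\gamma+\gamma^2=0$ has a solution $\gamma\in\hbar^2\cS^1$. Any two solutions $\gamma,\gamma'\in\hbar\cS^1$ are related by
$$\vartheta+\gamma=q(\vartheta+\gamma')q^{-1}-(Dq)q^{-1}$$
for some $q\in1+\hbar\cS^0$. The same holds in $\cH$.
\end{lem}

\begin{proof}
Start with $\gamma=0$, and suppose that the left hand side of the equation is $\hbar^nc$ with $n\ge2$. By the Bianchi identity it is killed by $D_\vartheta+[\gamma,-]$, so $c$ reduces to a cocycle. Since $H^2(\cS_0)=0$, we can add an element of $\hbar^n\cS^1$ to $\gamma$ and increase $n$.

If two solutions agree modulo $\hbar^n$, the leading coefficient of their difference is a cocycle. Since $H^1(\cS_0)=0$, it is removed by some $q\in1+\hbar^n\cS^0$. Both processes converge.
\end{proof}

Fix solutions $\gamma\in\hbar^2\cH^1$ and $\gamma_P\in\hbar^2\cS^1$, and put
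$$\nabla=D_\vartheta+\ad(\gamma,\gamma_P).$$
This is a derivation of $(\tO,\tP)$ with $\nabla^2=0$. By Proposition \ref{reduction} and (K2), its cohomology $(\cO^+,\cP^+)$ lies in degree $0$. It is a deformation of the product operad in that proposition.

In each colour, lift the identity of the factor $(\cO_0,\cP_0)$ to an idempotent $p$ of arity one. Decompose every component according to the actions of $p$ on the output and on the inputs. The mixed summands vanish modulo $\hbar$, hence vanish. So $(\cO^+,\cP^+)$ is a product of two operads. One of them is a deformation $(\cO,\cP)$ of $(\cO_0,\cP_0)$. The operad $\cO$ does not depend on $P$.

Since $\gamma$ and $\gamma_P$ vanish modulo $\hbar^2$, the elements $m$ and $m_P$ are cocycles modulo $\hbar^2$. By (K2) they extend to cocycles
$$J=m+\hbar^2j,\qquad J_P=m_P+\hbar^2j_P.$$
We use the same letters for their classes in $\cO$ and $\cP$. These classes are admissible.

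\subsection{The classical limit}

Put $\partial=[m,-]$ on $\fg(\cO')$. For $a\in\Omega$, denote by $\sigma a$ its shifted copy in $\fg(\cO')$.

\begin{lem}\label{kappa}
The map $\kappa(x)=x+\sigma\tau(x\cdot1)$, defined on primitive elements $x\in T'$, is a morphism of dg Lie algebras $\fB'[1]\to(\fg(\cO'),D+\partial)$. It fixes $\vartheta$.
\end{lem}

\begin{proof}
We have $\partial x=0$, and $Dx=dx-(s-t)\tau(x\cdot1)$ by Formula (\ref{D}). Moreover $\partial\sigma a=(s-t)(a)$ and $D\sigma a=-\sigma d_\omega a$. As $x\cdot1$ is primitive in $W_M$, we have $d_\omega\tau(x\cdot1)=-\tau(dx\cdot1)$. Adding these terms gives $(D+\partial)\kappa x=\kappa\,dx$.

Elements of arity zero commute, and $[x,\sigma\tau(c)]=\sigma\tau(x\cdot c)$. So $\kappa$ preserves brackets. Finally, $\vartheta\cdot1=0$.
\end{proof}

Let $\mathcal Z\subset\tO$ consist of the elements of negative degree and the $\nabla$-cocycles of degree $0$. It is a dg suboperad containing $J$. The maps $\tO\leftarrow\mathcal Z\to\cO^+$ are quasi-isomorphisms of topologically free complexes in each arity, so they remain quasi-isomorphisms modulo $\hbar^2$. There $J=m$ is associative. As the filtration of $\fg(-)$ by arity is complete, we obtain morphisms of dg Lie algebras
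\begin{equation}\label{zigzag}
\big(\fg(\tO/\hbar^2),D_\vartheta+\partial\big)\ \xleftarrow{\ \sim\ }\ \fg(\mathcal Z/\hbar^2)\ \longrightarrow\ \big(\fg(\cO/\hbar^2),[J,-]\big).
\end{equation}
The same holds modulo $\hbar$.

\begin{lem}\label{hkr}
Modulo $\hbar$, the map from $B[1]$ to the cohomology of $\fg(\cO_0)$ induced by $\kappa\iota$ and Diagram (\ref{zigzag}) is $\chi$.
\end{lem}

\begin{proof}
The element $\kappa\iota f=[\iota f]+\sigma\tau[f]$ is sent to $f$, since $[\iota f]$ has negative degree in $\cH$. The element $\kappa\iota X=[\iota X]$ is sent to $X$. For cocycles $b,c\in\fB_0$ of positive degree we have
$$(D+\partial)[b|c]=\pm[b\cdot c]\pm[b]\otimes[c].$$
So the map respects cup products up to sign. On $\Gamma(\Lambda^nA)$ it is therefore $\varepsilon_n\chi$, with a sign $\varepsilon_n$ independent of $A$, and $\varepsilon_0=\varepsilon_1=1$. Both maps preserve brackets. Taking brackets with functions in the case $A=TM$ gives $\varepsilon_n=\varepsilon_{n-1}$.
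\end{proof}

We arrive at our first main result.

\begin{theo}\label{main1}
Every Manin pair $(E,A)$ has a quantization. More precisely, the operad $\cO$ constructed above satisfies $\delta_J=\delta$ and $\varphi_J=\varphi$.
\end{theo}

\begin{proof}
By Lemma \ref{kappa}, $\kappa$ intertwines $d_\vartheta$ and $D_\vartheta+\partial$. By Proposition \ref{curved}(c), $\kappa\jmath$ is thus a chain map modulo $\hbar^2$ from $(B[1][[\hbar]],\hbar\delta)$ to $\fg(\tO)$. This map and those of Diagram (\ref{zigzag}) commute with the Bockstein operators. Lemma \ref{hkr} now gives $\delta_J=\delta$.

Write $\gamma=\hbar^2\gamma_2$. Modulo $\hbar$, the equation for $\gamma$ and Proposition \ref{curved}(b) give $D\gamma_2=-[\iota\varphi]$. The equation $\nabla J=0$ gives $Dj+\partial\gamma_2=0$. Therefore
$$(D+\partial)(\gamma_2+j)=\partial j-\kappa\iota\varphi$$
modulo $\hbar$. On the other hand, $\frac12[J,J]\equiv\hbar^2\partial j$ modulo $\hbar^3$. By Lemma \ref{hkr}, the class $\varphi_J$ of $\partial j$ is $\varphi$.
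\end{proof}

The second main result concerns the other colour.

\begin{theo}\label{main2}
Every Hamiltonian space $P$ of $(E,A)$ is quantized by a deformation $\cP$ over the operad $\cO$ of Theorem \ref{main1}. In particular, $U_P$ deforms to an algebra $S_\hbar$ whose complete modules form a module category over the monoidal category of complete $U_\hbar$-modules.
\end{theo}

\begin{proof}
Put $\beta=\psi_P(\alpha)$, a Hochschild $2$-cochain. Then $\beta\equiv\hbar\beta_1$ modulo $\hbar^2$, where $\beta_1=\psi_P(\iota u)$. In cohomology, $\psi_P\iota$ factors through a map on $\cX_P$ which preserves brackets and is the identity on functions. Hence
$$\beta_1(f,g)-\beta_1(g,f)=[[\beta_1,f],g]=\{f,g\}_P.$$
In $W_P$ we have $\vartheta\cdot[f]=0$ and $\vartheta\cdot[f|g]=[\beta(f,g)]$. So, modulo $\hbar^2$,
$$\nabla s(\tau[f])\equiv0,\qquad\nabla s(\tau[f|g])\equiv s(\tau[f])\,s(\tau[g])-s\big(\tau[fg+\hbar\beta_1(f,g)]\big).$$
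By (K2), $s(\tau[f])$ extends from order $\hbar^2$ on to a cocycle. Let $\tilde f\in\cP(0)$ be its class. It is coinvariant, because $s(a)\circ_0m_P=s(a)\otimes1=m_P\circ_0s(a)$. The second formula gives $\tilde f\tilde g-\tilde g\tilde f\equiv\hbar\{f,g\}_P$ modulo $\hbar^2$. The last assertion is Proposition \ref{monoidal}.
\end{proof}

\section{Dirac structures inside the quantization}\label{dirac}

We keep the operad $\cO$ fixed, and look in it for the other Dirac structures of $E$. We begin with those which are transverse to $A$.

\subsection{Dirac complements and multiplications}

\begin{theo}\label{complements}
The complement of $A$ indexed by $r\in\Gamma(\Lambda^2A)$ is a Dirac structure if and only if $\cO(2)$ contains an associative element $J+\hbar\eta$ such that $\eta$ reduces to a cocycle of class $r$.
\end{theo}

\begin{proof}
If $J'=J+\hbar\eta$ is associative, then $\varphi_{J'}=0$. By Lemma \ref{change}, the complement is a Dirac structure.

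Conversely, Proposition \ref{curved}(d) provides a primitive solution $\gamma_r$ of the equation in Lemma \ref{uncurve}. So $m$ is a cocycle for $D_\vartheta+\ad\gamma_r$. Let $q=1+\hbar q_1$ relate $\gamma_r$ to $\gamma$ as in that lemma. Conjugation by $q$ carries $D_\vartheta+\ad\gamma_r$ to $\nabla$. Thus
$$J_r=q\circ m\circ(q^{-1},q^{-1})\equiv m-\hbar\,\partial q_1\pmod{\hbar^2}$$
is an associative $\nabla$-cocycle. Modulo $\hbar$ we have $Dq_1=[\iota r]$, hence $(D+\partial)q_1=\kappa\iota r+\partial q_1$. By Lemma \ref{hkr}, the class of $-\partial q_1$ is $r$.
\end{proof}

\begin{rem}
An associative lift $J$ of $m$ makes $U_\hbar$ a quantum groupoid. Indeed, $R_\hbar=(\cO(0),J)$ is an associative deformation of $R$, so it has a unit $1$. The elements $J\circ_11$ and $J\circ_21$ are idempotent lifts of the identity, hence equal to it. Take $f\mapsto J\circ_1f$ and $f\mapsto J\circ_2f$ as source and target. By (K1), insertion into the iterated product identifies the $n$-th tensor power of $U_\hbar$ over $R_\hbar$ with $\cO(n)$.

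The bialgebroid axioms for the coproduct $h\mapsto h\circ J$ and the counit $h\mapsto h\circ1$ are then instances of the associativity of composition. Writing out $[J,f]$ and $[J,h]$ shows that $\delta_J$ is the classical limit of \cite{Xu}. So the statement conjectured there is the special case $\varphi=0$, and different Dirac complements of $A$ give quantum groupoids with the same monoidal category of modules.
\end{rem}

\subsection{Dirac structures and module categories}

The following construction extends that of \cite{Dr2,LWX2} to Manin pairs.

\begin{prop}\label{homogeneous}
Suppose that the Lie algebroid $A$ is integrable. Let $A'\subset E$ be a Dirac structure such that $\fh=A\cap A'$ has constant rank. Then there is a Hamiltonian space $P$, with a section $M\to P$, which determines $A'$. Thus $A'$ is recovered from the classical limit of the module category of Theorem \ref{main2}.
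\end{prop}

\begin{proof}
A complement of $\fh$ in $A'$ is isotropic and meets $A$ trivially, so it lies in a Lagrangian complement of $A$. For this choice $A'=\fh\oplus\fh^\circ$, where $\fh^\circ\subset A^*$ is the annihilator. The involutivity of $A'$ gives
$$\delta\Gamma(\fh)\subset\Gamma(\fh\wedge A),\qquad\varphi\in\Gamma(\fh\wedge\Lambda^2A).$$
Let $G$ be the source simply connected groupoid of $A$. By \cite{ILX}, it carries a multiplicative bivector field $\Pi$ with
$$[\Pi,\overrightarrow x]=\overrightarrow{\delta x},\qquad[\Pi,\overleftarrow x]=\pm\overleftarrow{\delta x},\qquad\tfrac12[\Pi,\Pi]=\overrightarrow\varphi-\overleftarrow\varphi,$$
where the arrows denote right and left invariant extensions.

The fields $\overleftarrow X$ with $X\in\Gamma(\fh)$ span a foliation which is nowhere tangent to $M$. On a neighbourhood of $M$, its leaves are the fibres of a submersion onto a transversal $P\supset M$. The target map and the right invariant fields descend to $P$. By the two inclusions above, $\Pi$ descends as well, and $\overleftarrow\varphi$ projects to zero. So $P$ is a Hamiltonian space.

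The normal bundle of $M$ in $P$ is $A/\fh$, which determines $\fh$. Since $\Pi$ is multiplicative, $\pi_P$ projects to zero in $\Lambda^2(A/\fh)$. Changing the complement by $r$ adds the image of $r$ to this projection. Hence $A'=\fh\oplus\fh^\circ$ for any complement for which the projection vanishes.
\end{proof}

Finally we ask when the module category comes from a deformation of the functions on $P$. The proof uses internal endomorphisms, as in \cite{Ost}.

\begin{prop}\label{algebra}
Let $P$ be a Hamiltonian space whose Lie algebroid cohomology $H^2(\nu^*A)$ vanishes. Then $R_P$ deforms to a topologically free $U_\hbar$-module $V$ which is an associative algebra for $\boxtimes$. The bilinear map on $V$ obtained by multiplying $J\otimes a\otimes b$ deforms the product of functions, and its commutator is $\hbar\{\,,\}_P$ modulo $\hbar^2$.
\end{prop}

\begin{proof}
The obstructions to deforming the $U_P$-module $R_P$ lie in $\mathrm{Ext}^2_{U_P}(R_P,R_P)$, which is $H^2(\nu^*A)$ by \cite{Rin}. So $R_P$ lifts to a topologically free $S_\hbar$-module $N$. Let $n\in N$ lift $1$.

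As a right $S_\hbar$-module, $\cP(1)$ deforms a projective module. Hence $N\boxtimes U_\hbar=\cP(1)\otimes_{S_\hbar}N$ is topologically free, with reduction $R_P\otimes_RU=U_P$. By (K1), it is the free $S_\hbar$-module on $z=J_P\otimes n$.

Put $V=\Hom_{S_\hbar}(N\boxtimes U_\hbar,N)$. Evaluation on $z$ identifies $V$ with $N$ as a $K$-module, and $V_0$ with the $U$-module $R_P$. For every complete $U_\hbar$-module $W$ we have
$$\Hom_{S_\hbar}(N\boxtimes W,N)=\Hom_{U_\hbar}(W,V).$$
So $V$ is the internal endomorphism algebra of $N$.

We compute its product modulo $\hbar^2$. Write $a(z)\equiv\tilde fn$ and $b(z)\equiv\tilde gn$ with coinvariant elements $\tilde f,\tilde g$. The value of the product on $z$ is obtained by applying $b\circ(a\boxtimes1)$ to $(J_P\circ_1J)\otimes n\equiv J_P\otimes z$. This gives
$$b(J_P\otimes\tilde fn)\equiv b(\tilde fz)\equiv\tilde f\tilde g\,n.$$
Theorem \ref{main2} completes the proof.
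\end{proof}

\begin{cor}
Let $\mathfrak a$ be a finite dimensional Lie bialgebra, and let $\mathfrak l$ be a Lagrangian subalgebra of its double. The local Poisson homogeneous space attached to $\mathfrak l$ is quantized by a module category over a quantized enveloping algebra of $\mathfrak a$. If $H^2(\mathfrak a\cap\mathfrak l,\R)=0$, it is quantized by a module algebra.
\end{cor}

\begin{proof}
Apply Theorem \ref{complements} with $r=0$, and Proposition \ref{homogeneous} with $P$ a ball. The action algebroid is transitive over a contractible base, so its cohomology is that of the isotropy algebra $\mathfrak a\cap\mathfrak l$. The second assertion thus follows from Proposition \ref{algebra}.
\end{proof}

\begin{rem}
Two cases remain outside our results: Courant algebroids which contain no Dirac structure, and Dirac structures whose intersection with $A$ jumps in rank.
\end{rem}

\end{document}
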